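# A Maximal Theorem along Planar Vector Fields, and a Case of Stein's Conjecture in Higher Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a Lipschitz vector field $v=(1,u)$ on the plane, let $\mathcal C_vf(x)$ be the Carleson operator of $f$ on the line through $x$ in the direction $v(x)$, evaluated at $x$. We prove that $\mathcal C_v$ is locally bounded on $L^p$, $1<p<\infty$, under a geometric condition on $v$. The condition holds for all real analytic fields, and for Lipschitz fields whose integral curves have curvature of one sign and bounded away from zero. It follows that, in every dimension, the Hilbert transform along a field $(v(x_1,x_2),w(x_1,x_2))$ is bounded on $L^2$, locally in $(x_1,x_2)$, for an arbitrary measurable function $w$. This is a case of Stein's conjecture in $\mathbb R^d$. The proof combines time-frequency analysis with an inverse theorem: a function that correlates with exponentials on many lines correlates with a plane wave.

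## 1. Introduction, Principal Theorems

Let $u:\mathbb R^2\to\mathbb R$ have Lipschitz constant at most one, and let $v=(1,u)$. Locally, every nonvanishing Lipschitz field takes this form after a rotation, a dilation and a change of length. We study the operator
$$
\mathcal C_vf(x)=\sup_{N\in\mathbb R}\ \sup_{0<\epsilon<r\le 1/2}\Bigl|\int_{\epsilon<|t|<r}f(x+tv(x))\,e^{-2\pi iNt}\,\frac{dt}t\Bigr|. \tag{1.1}
$$

The hypothesis concerns the lines that pass through a given point $y$. For $|t|\le1/2$, exactly one point $x$ with $x_1=y_1+t$ has $y$ on its line. The slope $\omega_y(t)$ of that line is the solution of $\omega=u(y_1+t,y_2+t\omega)$. Put
$$\rho(y,r)=\sup_{|t|\le r}|\omega_y(t)-u(y)|.$$
We call $v$ *regular at $y^0$* if there are $A,\alpha,r_0>0$ and a neighborhood $U$ of $y^0$ such that, whenever $y\in U$, $r\le r_0$ and $\rho(y,r)>0$,
$$
\rho(y,\epsilon r)\le A\epsilon^\alpha\rho(y,r),\qquad 0<\epsilon<1, \tag{1.2}
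$$
$$
|\{|t|\le r:\omega_y(t)\in S\}|\le Ar\Bigl(\frac{|S|}{\rho(y,r)}\Bigr)^{\alpha},\qquad S\subset\mathbb R\text{ Borel}. \tag{1.3}
$$
Condition (1.3) is modelled on the geometric condition of Bourgain [5], in which $S$ is an interval.

**1.4. Theorem.** *If $v$ is regular at each point of a compact set $K$, then $\mathcal C_v$ maps $L^p(\mathbb R^2)$ into $L^p(K)$ for all $1<p<\infty$.*

**1.5. Proposition.** *The field $v$ is regular at $y^0$ in each of these cases.*

(a) *$u$ is real analytic near $y^0$.*

(b) *$u$ is smooth near $y^0$, and $u(y^0+tv(y^0))-u(y^0)$ vanishes to finite order at $t=0$.*

(c) *The function $\kappa=\partial_1u+u\,\partial_2u$ has one sign and is bounded away from zero, almost everywhere near $y^0$.*

Case (c) requires no smoothness beyond the Lipschitz condition. Our main application is in higher dimensions. Write points of $\mathbb R^d$ as $(x,x')\in\mathbb R^2\times\mathbb R^{d-2}$.

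**1.6. Theorem.** *Let $v$ and $K$ be as in Theorem 1.4, let $d\ge3$, and let $w:\mathbb R^2\to\mathbb R^{d-2}$ be any measurable function. For $V(x,x')=(v(x),w(x))$ and $0<\epsilon<r\le1/2$,*
$$
\Bigl\|\int_{\epsilon<|t|<r}f(\,\cdot+tV(\cdot))\,\frac{dt}t\Bigr\|_{L^2(K\times\mathbb R^{d-2})}\le C\|f\|_{L^2(\mathbb R^d)},
$$
*where $C$ depends only on $v$ and $K$. The truncations may depend measurably on $x$.*

**1.7. Corollary.** *Let $u$ be any function with Lipschitz constant at most one, and let $f\in L^p(\mathbb R^2)$, $1<p<\infty$. Then*
$$
\lim_{N\to\infty}\int_{-1/2}^{1/2}f(x+tv(x))\,\frac{\sin2\pi Nt}{\pi t}\,dt=f(x)
$$
*at almost every $x$ where $v$ is regular or $\kappa(x)\ne0$.*

Stein's conjecture asks for an $L^2$ estimate for the truncated Hilbert transform along a Lipschitz field. In the plane, Lacey and Li [16] proved the single annulus estimate and showed that it contains Carleson's theorem [6]. See also their memoir [17] and the survey [8]. The planar conjecture was recently proved by OpenAI [18].

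For $d\ge3$ the literature known to us covers smooth fields with a curvature condition [7], real analytic fields [21], and fields that depend on one variable. In the last case a partial Fourier transform reduces the $L^2$ estimate to Carleson's theorem, an observation attributed to Coifman and El Kohen; see [2]. For fields that depend on two variables, the same reduction leads to (1.1). Theorem 1.6 lets all but two components of such a field be completely arbitrary.

Singular Radon transforms with maximal modulations were introduced by Pierce and Yung [20]. Becker [3] and Hsu and Lie [15] treated cases with linear modulation invariance. Those operators are convolutions before they are modulated, whereas (1.1) has no group structure in general. The simplest example, $u=x_1$, becomes the linearly modulated Hilbert transform along a parabola after a change of variables. This is Problem 1 of [15].

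We follow the outline of Fefferman's proof of Carleson's theorem [11]. Two new obstacles appear. The kernel is carried by a line, so a $TT^*$ argument at a single scale produces no oscillatory integral. Also, the number $N$ prescribes only one component of a frequency in the plane.

The first obstacle is removed by Proposition 6.1, an analogue over the reals of the low degree test of Arora and Sudan [1]. For the second, we sort pairs of a point and a scale according to how well $N$ is explained by a plane wave. At the $n$th level only about $2^n$ plane waves are relevant near a point. This lets us smooth the kernel around each of them, at the cost of a power of $n$.

The full conjecture in dimension three remains open. We do not remove the regularity hypothesis, and our constants depend on it. We also do not obtain Theorem 1.6 for $p\ne2$.

## 2. Definitions and Principal Lemma

We write $A\lesssim B$ for $A\le CB$, and $A\simeq B$ for $A\lesssim B\lesssim A$. The positive constants $c,C$ may change from line to line. They depend only on $v$, the point $y^0$ below, and the Lebesgue exponents. Put $e(t)=e^{2\pi it}$, $e_\xi(x)=e(\xi\cdot x)$ and $\widehat f(\xi)=\int f\,\overline{e_\xi}$. For $|t|\le1/2$, the map $x\mapsto x+tv(x)$ is a bijection with Jacobian $1+O(|t|)$.

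Fix a regular point $y^0$. We may assume $\alpha\le1/3$. Taking $S=\omega_y(I)$ in (1.3) gives, for intervals $I\subset[-r,r]$,
$$
\operatorname{osc}_I\omega_y\gtrsim(|I|/r)^{1/\alpha}\rho(y,r). \tag{2.1}
$$
Let $Z=\{y\in U:\rho(y,r_0)=0\}$. By (2.1), a point $y$ lies in $Z$ exactly when the integral curve of $v$ is straight near $y$.

Let $\Phi(s,\eta)$ be the point with abscissa $s$ on the integral curve through $(y_1^0,\eta)$. This map is bi-Lipschitz near $y^0$. Translate the dyadic grid so that $y^0$ is the center of a dyadic square $Q$, chosen so small that $\Phi(3Q)\subset U$ has diameter less than $r_0$. An integral curve in $\Phi(3Q)$ that meets $Z$ is then a segment contained in $Z$. Put $X=\Phi(Q)\setminus Z$.

**2.2. Definition.** Let $W(I,\eta)=|I|\operatorname{osc}_{s\in I}u(\Phi(s,\eta))$. A *cube of generation $j$* is a set $\Phi(I\times J)$, where $I$ is dyadic of length $2^{-j}$ and $J$ is a maximal dyadic interval with $|J|\le\inf_JW(I,\cdot)$.

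We use only generations $j\ge j_0$, where $j_0$ is large. The function $W$ is continuous in $\eta$, increases with $I$, is $O(|I|^2)$, and is positive exactly off $Z$. So the cubes form nested partitions of $\Phi(3Q)\setminus Z$. Let $\mathcal D_j$ be the cubes of generation $j$ in $X$, and let $R_j(x)$ be the one containing $x$.

For a cube $R$ of generation $j$, define two enlargements.

- $R^*$ is the union of the cubes of generation $j$ that meet a segment $\{x+tv(x):|t|\le2^{-j}\}$ with $x\in R$.
- $R^{**}$ is the union of the cubes $R'$ of generation $j$ with $R'^*\cap R^*\ne\emptyset$.

Both operations preserve inclusion. If $R'$ has generation at least $j$ and $R'^*$ meets $R^*$, then $R'\subset R^{**}$.

Choose $y\in R$, and put $r=2^{-j}$ and $\rho=\rho(y,r)$. The *normalized coordinates* $(s,z)$ of $R$ are given by
$$x=y+\bigl(rs,\ rsu(y)+r\rho z\bigr).$$
In these coordinates the segments above have the form $\{x+t(1,\tilde u(x)):|t|\le1\}$, where $\tilde u=(u-u(y))/\rho$.

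**2.3. Lemma.** *Let $R\in\mathcal D_j$ and $l\ge0$. The following hold in the normalized coordinates of $R$.*

(a) *$R$ lies over a unit interval, between two graphs of bounded slope whose vertical distance is $\simeq1$. The set $R^{**}$ lies in a fixed bounded set. On that set $\rho(x,r)\simeq\rho$, and $\tilde u$ is bounded and Hölder of order $\alpha$.*

(b) *If $R'\subset R^{**}$ has generation $j+l$, the linear part of the map from the coordinates of $R'$ to those of $R$ has norm $\lesssim2^{-l}$. Its inverse has norm $\lesssim2^{Cl}$.*

(c) *Let $\partial_lR$ be the set of $x$ for which $R_{j+l}(x)^{**}$ meets both $R$ and its complement. Then $|\partial_lR|\lesssim2^{-l}|R|$.*

*Proof.* Put $g(s)=(\omega_y(rs)-u(y))/\rho$. Then $\tilde u(s,sg(s))=g(s)$, and $\tilde u$ is $r$-Lipschitz in $z$. Hence
$$|\tilde u(s,z)-g(s)|\le r|z-sg(s)|.$$
Fix $\Lambda\ge1$. By (2.1) at radius $\Lambda r$, the function $g$ is bounded on $[-\Lambda,\Lambda]$ and has oscillation $\simeq1$ on each unit subinterval. So, for $j_0$ large, $\tilde u$ has oscillation $\simeq1$ along any graph over a unit interval that stays in a fixed bounded set.

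This applies to integral curves, and to the curve of base points of the lines through a point $x$. Thus $W(I,\eta)\simeq r\rho$ and $\rho(x,r)\simeq\rho$ on bounded sets, and the cubes of generation $j$ there have $|J|\simeq r\rho$. Finitely many applications of this fact locate $R$, $R^*$ and $R^{**}$.

Suppose $|x-x'|=\delta\le1$. Let $x''$ be the point with the abscissa of $x'$ whose line passes through $x$. Then $|\tilde u(x'')-\tilde u(x)|\lesssim\delta^\alpha$ by (1.2), and $x''$ is at vertical distance $O(\delta)$ from $x'$. This completes the proof of (a).

If $x$ is the chosen point of $R'$, the linear map in (b) is
$$(s,z)\mapsto2^{-l}\bigl(s,\ s\tilde u(x)+z\rho(x,2^{-l}r)/\rho\bigr).$$
By (2.1), $2^{-l/\alpha}\lesssim\rho(x,2^{-l}r)/\rho\lesssim1$, which gives (b). By (a) and (b), $\partial_lR$ lies within distance $C2^{-l}$ of the boundary of $R$, which gives (c). ∎

In particular, $R^{**}$ consists of boundedly many cubes of measure $\simeq|R|$. The sets $R^{**}$ of one generation have bounded overlap, and a cube has measure comparable to that of its parent.

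Let $\|\xi\|_R$ be the length of the linear functional $\xi$ in the coordinates of $R$. For $x\in R^{**}$ and $R'$ as in (b),
$$
2^{-j}|\xi\cdot v(x)|\lesssim\|\xi\|_R,\qquad
\Bigl|\int_Re_\xi\Bigr|\lesssim\frac{|R|}{\|\xi\|_R},\qquad
2^{-Cl}\lesssim\frac{\|\xi\|_{R'}}{\|\xi\|_R}\lesssim2^{-l}. \tag{2.4}
$$
The middle estimate follows from the divergence theorem.

For a measurable function $\chi(x,t)$ supported in $|t|\le1$, put
$$S_j^\chi f(x)=\int f(x+tv(x))\,\chi(x,2^jt)\,2^j\,dt.$$
Fix a smooth odd $\psi$, supported in $1/8\le|t|\le1/2$, with $\sum_j2^j\psi(2^jt)=1/t$. Fix also a bounded measurable function $N(x)$. We use three special cases:

- $A_j$, with $\chi=(1-|t|)_+$;
- $S_j$, with $\chi=\psi(t)$;
- $T_j$, with $\chi=\psi(t)e(-2^{-j}N(x)t)$.

From now on, $\|\cdot\|_p$ denotes the norm of a function in $L^p(X)$, or of an operator compressed to $L^p(X)$. Given $j_1$ and a measurable choice of integer intervals $\sigma(x)\subset[j_0,j_1]$, the model operator is
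$$Tf(x)=\sum_{j\in\sigma(x)}T_jf(x).$$

**2.5. Lemma.** *Let $1<p<\infty$. Each measurable $G\subset X$ has a subset $G'$ with $|G'|\ge|G|/2$ and $\|\mathbf 1_{G'}T\|_p\lesssim1$. The constant is independent of $G$, $N$, $\sigma$ and $j_1$.*

## 3. A Maximal Function Estimate

This section treats the operators without modulation. Parametrize lines by $z=b+as$, and write $h_{a,b}(s)=h(s,b+as)$. The Fourier transform of $h_{a,b}(s)$ in $(s,b)$ is $\widehat h(\xi_1-a\xi_2,\xi_2)$. Since
$$\int_{|a|\le\Lambda}\frac{da}{1+(\xi_1+a\xi_2)^2}\lesssim\frac1{1+|\xi|},$$
we have
$$
\int_{|a|\le\Lambda}\int\|h_{a,b}\|_{H^{-1}(\mathbb R)}^2\,db\,da\lesssim\|h\|_{H^{-1/2}(\mathbb R^2)}^2. \tag{3.1}
$$

**3.2. Lemma.** *Work in the normalized coordinates of $R\in\mathcal D_j$. Let $\ell_x$ be the line through $x$ with slope $\tilde u(x)$, and let $\Lambda$ be a sufficiently large constant.*

(a) *If $0\le\Theta\lesssim1$ is a function of lines, then $\int_R\Theta(\ell_x)\,dx\lesssim\bigl(\iint_{|a|,|b|\le\Lambda}\Theta\bigr)^c$.*

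(b) *For some $q_0<2$, we have $\|A_jf\|_{L^2(R)}\lesssim\|f\|_{L^{q_0}(R^*)}$.*

(c) *If $|h|\lesssim1$ is supported in a fixed bounded set, and $\chi$ is $1$-Lipschitz in $t$, then $\|S_j^\chi h\|_{L^1(R)}\lesssim\|h\|_{H^{-1/2}}^c$.*

*Proof.* Let $S$ be a set of lines, and let $S_y$ be the set of slopes of those through $y$. Average over $|t|\le1$ and substitute $y=x+t(1,\tilde u(x))$. By (1.3) and Lemma 2.3(a),
$$|\{x\in R:\ell_x\in S\}|\lesssim\int_{R^*}|S_y|^\alpha\,dy\lesssim|S|^\alpha.$$
Part (a) now follows from Chebyshev's inequality.

Let $F\subset R^*$ have vertical slices $F_s$. The same substitution, followed by Hölder's inequality, gives
$$
\|A_j\mathbf 1_F\|_{L^2(R)}^2\lesssim\int_F\int_{-2}^2\Bigl(\frac{|F_{y_1+k}|}{|k|}\Bigr)^\alpha dk\,dy\lesssim|F|^{1+\alpha}.
$$
Summing over level sets proves (b) for any $q_0>2/(1+\alpha)$.

Finally, $|S_j^\chi h(x)|$ is at most a constant times the $H^{-1}$ norm of $h$ on $\ell_x$. So (c) follows from (a) and (3.1). ∎

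We will use (b) in the following way. Suppose that an operator is bounded on $L^\infty$, and from $L^{q_0}(R^*)$ to $L^2(R)$. If its norm from $L^\infty$ to $L^1(R)$ is $\delta$, then by interpolation its $L^2$ norm is $\lesssim\delta^c$. Such $L^2$ estimates can then be summed over $R\in\mathcal D_j$.

Let $\mathbb E_j$ be conditional expectation onto $\mathcal D_j$, with $\mathbb E_j=0$ for $j<j_0$. Put $\mathbb D_j=\mathbb E_{j+1}-\mathbb E_j$.

**3.3. Lemma.** *For $j\ge j_0$, $l\ge0$, and $\chi$ that is $1$-Lipschitz in $t$, each of the operators*
$$S_j^\chi\mathbb D_{j+l},\qquad\mathbb D_{j+l}A_j,\qquad\mathbb D_{j+l}S_j,\qquad S_j\mathbb E_{j-l},\qquad\mathbb E_{j-l}S_j$$
*has $L^2$ norm $\lesssim2^{-cl}$.*

*Proof.* For the first three operators, work in the coordinates of $R\in\mathcal D_j$ with $|f|\le\mathbf 1_{R^*}$.

The function $h=\mathbb D_{j+l}f$ has mean zero on cubes of diameter $\lesssim2^{-l}$. So $|\widehat h(\xi)|\lesssim2^{-l}|\xi|$, and hence $\|h\|_{H^{-1/2}}\lesssim2^{-cl}$. Now apply Lemma 3.2(c).

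Next, let $f_\epsilon$ be a mollification of $f$ at scale $\epsilon$. Then $\|f-f_\epsilon\|_{H^{-1/2}}\lesssim\epsilon^{1/2}$, while $S_jf_\epsilon$ is Hölder of order $\alpha$ with constant $\lesssim\epsilon^{-1}$. Thus
$$\|\mathbb D_{j+l}S_jf\|_{L^1(R)}\lesssim\epsilon^c+\epsilon^{-1}2^{-\alpha l}.$$
Optimize in $\epsilon$. The same proof works for $A_j$.

For the last two operators, take $R\in\mathcal D_{j-l}$. The functions $S_j\mathbf 1_R$ and $S_j^*\mathbf 1_R$ are bounded and supported in $R^{**}$. Off $\partial_lR$, the first vanishes because $\int\psi=0$. The second is $O(2^{-j})$ there, because the Jacobian is $1+O(|t|)$. Since $j\ge l$, both have squared $L^2$ norm $\lesssim2^{-l}|R|$. Sum over $R$. ∎

Write $M_df=\sup_j|\mathbb E_jf|$, and let $\mathcal Mf(x)$ be the supremum of the averages of $|f|$ over the sets $R_j(x)^{**}$. The set $\{\mathcal Mf>C\lambda\}$ is covered by the sets $R^{**}$, where $R$ runs over the maximal cubes on which $|f|$ has average above $\lambda$. So $\mathcal M$ is bounded on $L^p$ for $p>1$.

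**3.4. Proposition.** *For $1<p<\infty$, the operator $Mf=\sup_jA_j|f|$ is bounded on $L^p(X)$, and $(f_j)\mapsto(A_jf_j)$ is bounded on $L^p(\ell^2)$.*

*Proof.* We use the iteration of [9]. Let $B_j$ be either $A_j$ or $A_j^*$. Then
$$\sup_j|B_jf|\lesssim\mathcal Mf+\sum_{l\ge0}G_lf,\qquad G_lf=\Bigl(\sum_j|B_j\mathbb D_{j+l}f|^2\Bigr)^{1/2},$$
and $\|G_l\|_2\lesssim2^{-cl}$ by Lemma 3.3. So $\sup_jB_j$ is bounded on $L^2$.

Suppose that it is bounded on $L^q$. By positivity, $(B_j)$ is bounded on $L^q(\ell^\infty)$ and on $L^1(\ell^1)$. It is therefore bounded on $L^s(\ell^2)$, where $2/s=1+1/q$. Burkholder's inequality gives $\|G_l\|_s\lesssim1$, and interpolation bounds $\sup_jB_j$ on $L^p$ for $s<p\le2$.

Iteration reaches every $p>1$. The vector valued estimate for $p>2$ follows by duality. ∎

**3.5. Lemma.** *For $k,l\in\mathbb Z$, put $S_j^{k,l}=\mathbb D_{j+k}S_j\mathbb D_{j+l}$ and $S_*^{k,l}f=\sup_J\bigl|\sum_{j_0\le j\le J}S_j^{k,l}f\bigr|$. Then*
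$$\|S_*^{k,l}\|_p\lesssim2^{-c(|k|+|l|)},\qquad1<p<\infty.$$

*Proof.* The summands are martingale differences. For $p=2$, use Doob's inequality and Lemma 3.3. For general $p$, the martingale inequalities of Burkholder and Stein, together with Proposition 3.4, give the bound $O(1)$. Interpolate. ∎

## 4. Proofs of the Theorems

*Proof of Theorem 1.4.* By compactness it is enough to work in a small neighborhood of $y^0$. The range $|t|\ge2^{-j_0-3}$ is controlled by Minkowski's inequality.

On $Z$, the integral curves are lines. The estimate there follows from Fubini's theorem and the Carleson–Hunt theorem with maximal truncations [13, Chapter 6]. That theorem states that the one dimensional version of (1.1) is bounded on $L^p(\mathbb R)$ for $1<p<\infty$.

Off $Z$, the short segments stay in $X$. Linearize the supremum, using finitely many values of $N$, $\epsilon$ and $r$. The resulting operator differs from a model operator $T$ by $O(Mf)$. Lemma 2.5 with $G=\{|Tf|>\lambda\}$ shows that $T$ is of weak type $(p,p)$ for every $1<p<\infty$. Marcinkiewicz interpolation finishes the proof. ∎

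*Proof of Theorem 1.6.* Let $f_\eta(x)$ be the partial Fourier transform of $f$ in $x'$. The partial Fourier transform of the function to be estimated is
$$\int_{\epsilon<|t|<r}f_\eta(x+tv(x))\,e(t\,\eta\cdot w(x))\,\frac{dt}t.$$
Its modulus is at most $\mathcal C_vf_\eta(x)$. Apply Theorem 1.4 and Plancherel's theorem. ∎

*Proof of Proposition 1.5.* In cases (a) and (b) there is an integer $m$ such that, near $(y^0,0)$,
$$|\partial_t^{m+1}\omega_y(t)|\lesssim\sum_{k=1}^m|\partial_t^k\omega_y(t)|.$$
In case (a), this holds because the ring of analytic germs in $(y,t)$ is Noetherian. In case (b), the right side is nonzero for large $m$, because $\omega_y(t)-u(y)$ is comparable to $u(y+tv(y))-u(y)$. By Gronwall's inequality, we may put $t=0$ on the right side.

Let $\rho'=\sum_{k=1}^m|\omega_y^{(k)}(0)|r^k$. If $\rho'=0$, then $\omega_y$ is constant. Otherwise, the function $g(s)=(\omega_y(rs)-u(y))/\rho'$ is within $O(r)$, in $C^{m+1}[-1,1]$, of a polynomial of degree at most $m$ that vanishes at $0$ and has norm $\simeq1$. For small $r$ this gives $\rho(y,r)\simeq\rho'$, and (1.2) follows.

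Moreover, $[-1,1]$ splits into boundedly many intervals, on each of which $|g^{(k)}|\gtrsim1$ for some $1\le k\le m$. So $g$ has boundedly many intervals of monotonicity, and van der Corput's sublevel estimate gives $|\{|g'|<\epsilon\}|\lesssim\epsilon^{1/m}$. Hence $|g^{-1}(S)|\lesssim\epsilon^{1/m}+|S|/\epsilon$, which proves (1.3).

For smooth $u$ we have $\omega_y'=\kappa/(1-t\partial_2u)$, with the right side evaluated at the base point. In case (c), the lower bound for $|\kappa|$ survives mollification of $u$. Passing to the limit, $\omega_y$ is uniformly bi-Lipschitz. So (1.2) and (1.3) hold with $\alpha=1$. ∎

*Proof of Corollary 1.7.* The limit holds for smooth $f$. On the open set of regular points, Theorem 1.4 extends it to $L^p$.

Outside a set of arbitrarily small measure, $u$ and its gradient agree with those of a $C^1$ function [10, 3.1.16]. Where $\kappa\ne0$, that function defines a regular field by Proposition 1.5(c), after a localization and a dilation. The integral at $x$ depends on $u$ only through $u(x)$. By the Riemann–Lebesgue lemma, the size of the truncation does not affect the limit. ∎

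## 5. The Main Lemmas

Fix $G$. Fix also $1<q<\infty$ such that $p=2$ or $p$ lies strictly between $2$ and $q$. For $\xi\in\mathbb R^2$ put
$$D_j(x,\xi)=2^{-j}|N(x)-\xi\cdot v(x)|.$$
Note that $|T_je_\xi(x)|=|\widehat\psi(D_j(x,\xi))|\lesssim(1+D_j(x,\xi))^{-1}$.

For $n\ge1$ and $R\in\mathcal D_j$, call $(R,\xi)$ *$n$-heavy* if
$$|\{x\in R\cap G:D_j(x,\xi)<2^n\}|>2^{-n}|R|.$$
Let $\nu_n(x)$ be the least $j$ for which there is an $n$-heavy pair $(R,\xi)$, of generation at most $j$, with $x\in R$ and $D_j(x,\xi)<2^n$. It is $\infty$ if there is no such $j$, and we put $\nu_0=\infty$. These conditions are open in $\xi$, so $\nu_n$ is measurable.

We have $\nu_n\le\nu_{n-1}$. Taking $\xi=0$ shows that, for almost every $x\in G$, $\nu_n(x)=j_0$ when $n$ is large. Thus $T=\sum_{n\ge1}T^{(n)}$ on $G$, where $T^{(n)}$ uses the scales
$$\sigma_n(x)=\{j\in\sigma(x):\nu_n(x)\le j<\nu_{n-1}(x)\}.$$

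At level $n$ we use the parameters
$$L=C_0n^22^n,\qquad m_1=B_1n,\qquad m=B_2n.$$
The integers $C_0,B_0,B_1,B_2$ are chosen large, in that order; $B_0$ appears in Lemma 5.2. They are independent of $n$.

**5.1. Lemma (Density).** *Let $R\in\mathcal D_i$ and $\xi\in\mathbb R^2$. The set of $x\in R\cap G$ such that $D_j(x,\xi)<2^{n-1}$ for some $j$ with $i\le j<\nu_{n-1}(x)$ has measure $\lesssim2^{-n}|R|$.*

*Proof.* We may assume $n\ge2$, and restrict to $j\le J$. Call a cube $R'$ heavy if $(R',\xi)$ is $(n-1)$-heavy. If $x$ belongs to the set with witness $j$, then no cube of generation at most $j$ that contains $x$ is heavy. So we may assume that $R$ is not heavy.

Partition $R$ into maximal cubes $R'$ that are heavy or have generation $J+1$. The parent $R''$ of $R'$ is not heavy; let $j''$ be its generation. A point of our set that lies in $R'$ has a witness $j\le j''$, and so $D_{j''}(x,\xi)<2^{n-1}$. These points have measure at most $2^{1-n}|R''|\lesssim2^{-n}|R'|$. Sum over $R'$. ∎

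**5.2. Lemma (Counting).** *There is a set $G'\subset G$ with $|G'|\ge|G|/2$, and for each $n$ there is a countable family $\mathcal T_n$ of pairs $\tau=(R_\tau,\xi_\tau)$ with $R_\tau\in\mathcal D_{j_\tau}$, called tops, with these properties.*

(i) *$\sum_{\tau\in\mathcal T_n}\mathbf 1_{R_\tau^*}\le L$.*

(ii) *If $x\in G'$ and $\nu=\nu_n(x)<\infty$, some top satisfies $x\in R_\tau$, $j_\tau\le\nu$ and $D_\nu(x,\xi_\tau)\le2^{B_0n}$.*

(iii) *If $x\in G'\cap R_\tau$, then $R_{j_\tau+m_1}(x)^{**}\subset R_\tau$.*

*Proof.* Let $B$ be large in terms of $C_0$. Go through the cubes $R$ in order of increasing generation. Select an $n$-heavy pair $(R,\xi)$ as long as both of the following hold:

- at most $L$ pairs selected so far have a cube containing $R$;
- $\|\xi-\xi_\tau\|_R>2^{Bn}$ for each of those pairs.

Let $F_\tau=\{x\in R_\tau\cap G:D_{j_\tau}(x,\xi_\tau)<2^n\}$. Suppose that $\tau'$ was selected before $\tau$ and $R_{\tau'}\supset R_\tau$. On $F_\tau\cap F_{\tau'}$ we have
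$$2^{-j_\tau}|(\xi_\tau-\xi_{\tau'})\cdot v(x)|<2^{n+1}.$$
This confines the normalized slope $\tilde u(x)$ to an interval of length $\lesssim2^{(1-B)n}$. By Lemma 3.2(a),
$$|F_\tau\cap F_{\tau'}|\lesssim2^{c(1-B)n}|R_\tau|.$$
There are at most $L$ such $\tau'$. So the part of $F_\tau$ not covered by earlier sets has measure at least $2^{-n-1}|R_\tau|$. These parts are disjoint, and therefore $\sum_\tau|R_\tau|\le2^{n+1}|G|$.

Put
$$\Omega_n=\Bigl\{\sum_\tau\mathbf 1_{R_\tau^{**}}>L\Bigr\}\cup\bigcup_\tau\partial_{m_1}R_\tau.$$
Then $|\Omega_n|\lesssim(C_0^{-1}n^{-2}+2^{n-m_1})|G|$. Hence $G'=G\setminus\bigcup_n\Omega_n$ has at least half the measure of $G$. Let $\mathcal T_n$ consist of the selected pairs whose cubes meet $G'$. Property (iii) is immediate.

Given finitely many tops whose sets $R_\tau^*$ have a common point, take one of greatest generation. Its cube lies in all of the sets $R_\tau^{**}$ and contains a point of $G'$. This proves (i).

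For (ii), let $(R,\xi)$ be a heavy pair that realizes $\nu_n(x)$. Since $R\not\subset\Omega_n$, the selection in $R$ did not stop because of the bound $L$. So some top has $R_\tau\supset R$ and $\|\xi-\xi_\tau\|_R\le2^{Bn}$. Now use (2.4). ∎

For $x\in G'$ set
$$
\mathcal T(x,j)=\{\tau\in\mathcal T_n:x\in R_\tau,\ j_\tau\le j,\ D_j(x,\xi_\tau)\le1\}. \tag{5.3}
$$
This set increases with $j$ and has at most $L$ elements. By (ii), it is nonempty for $j\ge\nu_n(x)+m$.

The next three lemmas are proved in Sections 6 and 7.

**5.4. Lemma (Single scale).** *If $E\subset\{x\in G:j<\nu_{n-1}(x)\}$, then $\|\mathbf 1_ET_j\|_2\lesssim2^{-cn}$.*

**5.5. Lemma (Antichain).** *Let $E\subset G'$, and let $j(x)\in\sigma_n(x)$ be measurable on $E$. Then $Uf(x)=\mathbf 1_E(x)T_{j(x)}f(x)$ satisfies*
$$\|U\|_q\lesssim1,\qquad\|U\|_2\lesssim2^{-cn}.$$

**5.6. Lemma (Forest).** *Let $\mathcal F\subset\mathcal T_n$, and let $E_\tau\subset G'$, $\tau\in\mathcal F$, be disjoint sets. Let $\sigma'(x)\subset[j_0,j_1]$ be a measurable choice of nonempty intervals such that, for $x\in E_\tau$ and $j\in\sigma'(x)$,*
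$$j+m<\nu_{n-1}(x),\qquad\tau\in\mathcal T(x,j-m),\qquad\mathcal F\cap\mathcal T(x,j+m)=\{\tau\}.$$
*Then $Uf(x)=\sum_\tau\mathbf 1_{E_\tau}(x)\sum_{j\in\sigma'(x)}T_jf(x)$ satisfies*
$$\|U\|_q\lesssim n^4,\qquad\|U\|_2\lesssim n^22^{-n/2}.$$

*Proof of Lemma 2.5.* Fix $n$. For $x\in G'$ and $0\le i\le\log_2L$, let $\sigma^i(x)$ be the interval of $j\in\sigma_n(x)$ such that $j+m<\nu_{n-1}(x)$ and
$$2^i\le\#\mathcal T(x,j-m)\le\#\mathcal T(x,j+m)<2^{i+1}.$$
These intervals omit only $O(mn)=O(n^2)$ elements of $\sigma_n(x)$. The omitted scales give $O(n^2)$ operators covered by Lemma 5.5.

Grouping by the number of tops comes from [11]. We now separate the tops by a random choice. Fix $i$, and write $\sigma^i(x)=[j_-,j_+]$ when this interval is nonempty. Put
$$\mathcal T^-=\mathcal T(x,j_--m),\qquad\mathcal T^+=\mathcal T(x,j_++m).$$
Form $\mathcal F$ by including each top independently with probability $\theta=2^{-i-1}$. Let $E_\tau$ be the set of $x$ for which $\mathcal F\cap\mathcal T^+=\{\tau\}$ and $\tau\in\mathcal T^-$. The probability that $x$ lies in some $E_\tau$ is
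$$\pi(x)=\#\mathcal T^-\cdot\theta(1-\theta)^{\#\mathcal T^+-1}\ge\tfrac18.$$
So the operator with scales $\sigma^i(x)$ is $\pi(x)^{-1}$ times an average of operators covered by Lemma 5.6.

Summing over $i$, we obtain
$$\|\mathbf 1_{G'}T^{(n)}\|_q\lesssim n^5,\qquad\|\mathbf 1_{G'}T^{(n)}\|_2\lesssim2^{-cn}.$$
Interpolate, and sum over $n$. ∎

## 6. The Single Scale Lemma: A Line Test

**6.1. Proposition.** *Let $|f|\le1$ be supported in $B=[-\Lambda,\Lambda]^2$. Then, with an implied constant depending on $\Lambda$,*
$$\int_{|a|\le\Lambda}\int\bigl\|\widehat{f_{a,b}}\bigr\|_\infty\,db\,da\lesssim\|\widehat f\|_\infty^c.$$

The proof follows the degree lowering method of Peluse and Prendiville [19]. Step 1 is the Cauchy–Schwarz argument of Gowers [12]. Step 3 rests on the infinitesimal rigidity of the graph $K_{3,3}$; see [4]. Step 4 plays the role of the symmetry argument of Green and Tao [14].

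*Proof.* Let $\epsilon$ be the left side. Call a quantity *large* if its modulus is $\gtrsim\epsilon^C$, and *tame* if its modulus is $\lesssim\epsilon^{-C}$. A set is large if its measure is large. We must show that $\|\widehat f\|_\infty$ is large. Write $v_a=(1,a)$ and $\Delta_hF(x)=F(x+h)\overline{F(x)}$.

There are a large set $S$ of lines and a measurable function $N(a,b)$ such that $\widehat{f_{a,b}}(N(a,b))$ is large on $S$. Define
$$G_a(x)=\mathbf 1_B(x)\,\gamma(a,b)\,e(N(a,b)x_1),\quad b=x_2-ax_1,\qquad F=\int_{|a|\le\Lambda}G_a\,da.$$
Here $\gamma$ vanishes off $S$, and is unimodular on $S$ and chosen so that $\langle f,F\rangle$ is large. Then $\|F\|_2^2=\int\langle F,G_a\rangle\,da$ is large. Hence $\iint\|\widehat{F_{a,b}}\|_\infty$ is large.

*Step 1: many differences of $F$ have a large Fourier coefficient.* A function $\phi$ supported in a fixed interval satisfies
$$\|\widehat\phi\|_\infty^4\lesssim\|\widehat\phi\|_4^4=\int\Bigl|\int\phi(s+k)\overline{\phi(s)}\,ds\Bigr|^2dk.$$
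Apply this to $F_{a,b}$. By positivity we may integrate over all $a\in\mathbb R$. Expand the square and substitute $h=kv_a$. We find that $\int_{\mathbb R}\Gamma(\lambda)\,d\lambda$ is large, where
$$\Gamma(\lambda)=\iint F(x)\,\overline{F(x+h)}\ \overline{F(x+\lambda h)}\,F(x+(1+\lambda)h)\,dx\,dh.$$
Since $|\Gamma(\lambda)|\lesssim(1+|\lambda|)^{-2}$, there is a $\lambda$ for which $\Gamma(\lambda)$, $\lambda$ and $1+\lambda$ are all large.

Make the shifts
$$x\to x+z_1+z_2+z_3,\qquad h\to h-z_1-\frac{z_2}\lambda-\frac{z_3}{1+\lambda},$$
and average over $z_i\in[0,1]^2$. Only tame $(x,h)$ contribute, so we may fix them. Then
$$\int F(x+z_1+z_2+z_3)\,b_1(z_2,z_3)\,b_2(z_1,z_3)\,b_3(z_1,z_2)\,dz$$
is large for some bounded functions $b_i$. Apply Cauchy–Schwarz in $(z_1,z_2)$ to remove $b_3$, and then use Plancherel's theorem in these variables. This shows that $\int\|\widehat{\Delta_hF}\|_\infty\,dh$ is large. So there are a large bounded set $H$ and a measurable function $\xi(h)$ such that $\widehat{\Delta_hF}(\xi(h))$ is large on $H$.

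*Step 2: an equation for $\xi$.* For a suitable unimodular function $\gamma'$, the integral
$$\int_H\gamma'(h)\iint G_a(x+h)\,\overline{F(x)}\,e(-\xi(h)\cdot x)\,dx\,da\,dh$$
is large. Apply Cauchy–Schwarz in $(x,a)$, duplicating $h$ as $h'$, and write $x=(s,b+as)$. The integral in $s$ is a bounded multiple of the integral of $e(\theta s)$ over an interval, where
$$\theta=N(a,b+h_2-ah_1)-N(a,b+h_2'-ah_1')-(\xi(h)-\xi(h'))\cdot v_a.$$
So $\theta$ is tame on a large set of $(h,h',a,b)$.

Fix $h'$ and $b$. For a large set of $(h,a)$, the number $\xi(h)\cdot v_a$ agrees, up to a tame error, with a function of $a$ and $h_2-ah_1$. Such a function depends only on the line through $h$ with slope $a$.

By Cauchy–Schwarz, $(h,a)$ and $(h+kv_a,a)$ both have this property for a large set of $(h,a,k)$. Discard the values of $k$ that are too small, and put $p=h+kv_a$. We obtain a large set of pairs $(h,p)\in H^2$ for which
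$$
(\xi(h)-\xi(p))\cdot(h-p)\quad\text{is tame.} \tag{6.2}
$$

*Step 3: rigidity.* By Hölder's inequality, there are points $p_1,p_2,p_3$ spanning a triangle of large area, and a large set $H'\subset H$, such that (6.2) holds for $(h,p_i)$ whenever $h\in H'$.

Let $\xi_0+Ph$ be the affine map that agrees with $\xi$ at the three points $p_i$. Put $\tilde\xi(h)=\xi(h)-\xi_0-Ph$ and $\mathsf q(z)=z\cdot Pz$. For $h\in H'$, the three numbers
$$\tilde\xi(h)\cdot(h-p_i)+\mathsf q(h-p_i)$$
are tame. Multiply them by the barycentric coordinates $\beta_i(h)$ of $h$, which are tame, and add. The terms with $\tilde\xi$ cancel, leaving
$$\sum_i\beta_i(h)\,\mathsf q(p_i)-\mathsf q(h).$$
This polynomial is tame on a large set. By the Remez inequality its coefficients are tame, so those of $\mathsf q$ are tame.

It follows that $\tilde\xi(h)\cdot(p_i-p_1)$ is tame, and hence that $\tilde\xi(h)$ is tame. So, for some real $\mu$ and with $h^\perp=(-h_2,h_1)$, we have $\xi(h)=\xi_0+\mu h^\perp$ on $H'$, up to a tame error. The functions $\widehat{\Delta_hF}$ are uniformly Lipschitz. By the pigeonhole principle we may change $\xi_0$ so that $\widehat{\Delta_hF}(\xi_0+\mu h^\perp)$ is large on a large set.

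*Step 4: $\mu$ is tame.* With $y=x+h$ we have
$$h^\perp\cdot x=y_1y_2+x_1x_2-h_1h_2-2x_1y_2.$$
So there are functions $F_0,F_1,F_2$ with bounded $L^2$ norms for which
$$\mathcal I=\iint F_0(y-x)\,F_1(y)\,F_2(x)\,e(2\mu x_1y_2)\,dx\,dy$$
is large. Let a tilde denote the Fourier transform in the second variable. Then
$$\mathcal I=\iiint\widetilde F_0(y_1-x_1,\theta)\,\widetilde F_2(x_1,\theta)\,\widetilde F_1(y_1,-\theta-2\mu x_1)\,dx_1\,dy_1\,d\theta.$$
Apply Cauchy–Schwarz in $(x_1,y_1)$, separating the last factor from the first two, and then in $\theta$. This gives $|\mathcal I|\lesssim|\mu|^{-1/2}$, so $\mu$ is tame.

By the pigeonhole principle again, we may take $\mu=0$. Then
$$\int\bigl|\widehat{\Delta_hF}(\xi_0)\bigr|^2dh=\int|\widehat F(\theta)|^2\,|\widehat F(\theta-\xi_0)|^2\,d\theta$$
is large. Hence $\widehat F(\xi)$ is large for some $\xi$.

*Step 5: return to $f$.* By the definition of $F$, the number $N(a,b)-\xi\cdot v_a$ is tame on a large subset of $S$. On each line of that subset, $f'=e_{-\xi}f$ has a large Fourier coefficient at a tame frequency, and so has large $H^{-1}$ norm. By (3.1), $\|f'\|_{H^{-1/2}}$ is large. Finally,
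$$\|f'\|_{H^{-1/2}}^2\lesssim t\|\widehat f\|_\infty^2+t^{-1}\qquad\text{for all }t\ge1.$$
So $\|\widehat f\|_\infty$ is large. ∎

*Proof of Lemma 5.4.* Work in the normalized coordinates of $R\in\mathcal D_j$. Let $|g|\le\mathbf 1_{E\cap R}$ and $F=T_j^*g$. This function is bounded and supported in $R^*$. By Lemma 5.1, for every $\xi$,
$$|\widehat F(\xi)|\le\int_{E\cap R}|T_je_\xi|\lesssim2^{-n}.$$

Since $\widehat\psi$ is integrable, $|T_jF(x)|\lesssim\|\widehat{F_{a,b}}\|_\infty$ when $\ell_x$ is the line $(a,b)$. Proposition 6.1 and Lemma 3.2(a) therefore give $\|T_jF\|_{L^1(R)}\lesssim2^{-cn}$. Hence
$$\|F\|_{L^1}^2\lesssim\|F\|_{L^2}^2=\langle T_jF,g\rangle\lesssim2^{-cn}.$$
By duality, $\mathbf 1_{E\cap R}T_j$ has norm $\lesssim2^{-cn}$ from $L^\infty$ to $L^1$. Conclude with the remark after Lemma 3.2. ∎

## 7. The Antichain and Forest Lemmas: Orthogonality

*Proof of Lemma 5.5.* The $L^q$ bound holds because $|Uf|\lesssim Mf$.

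For the $L^2$ bound, let $E_j=\{x\in E:j(x)=j\}$ and $U_j=\mathbf 1_{E_j}T_j$. Let $\|g\|_2=1$, and expand $\|U^*g\|_2^2$. By Lemma 5.4, the terms with $|j-j'|\le m$ contribute at most
$$(2m+1)\sum_j\|U_j^*g\|_2^2\lesssim m2^{-cn}.$$
It remains to bound
$$
\sum_{j'}\langle U_{j'}\phi_{j'-m-1},g\rangle,\qquad\phi_J=\sum_{j\le J}U_j^*g. \tag{7.1}
$$

Partition $E$ into sets $E^\tau$ by assigning to each point a top given by Lemma 5.2(ii). On $E^\tau\cap E_j$ we have $T_jf=e_{\xi_\tau}S_j^\chi(e_{-\xi_\tau}f)$, where
$$\chi(x,t)=\psi(t)\,e\bigl(2^{-j}(\xi_\tau\cdot v(x)-N(x))t\bigr).$$
This function has Lipschitz constant $\lesssim2^{B_0n}$ in $t$. Thus
$$U_j^*g=\sum_\tau e_{\xi_\tau}h_{\tau,j},\qquad h_{\tau,j}=(S_j^\chi)^*\bigl(e_{-\xi_\tau}g\mathbf 1_{E^\tau\cap E_j}\bigr).$$
The function $h_{\tau,j}$ is supported in $R_\tau^*$, and $|h_{\tau,j}|\lesssim A_j^*(|g|\mathbf 1_{E^\tau\cap E_j})$.

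Define $\tilde\phi_J$ by replacing $h_{\tau,j}$ with $\mathbb E_{j+m_1}h_{\tau,j}$ in $\phi_J$. For fixed $\tau$ and $l\ge m_1$, the sums $\sum_{j\le J}\mathbb D_{j+l}h_{\tau,j}$ form a martingale supported in $R_\tau^*$. By Lemma 3.3, its maximal function has $L^2$ norm $\lesssim2^{B_0n-cl}\|g\mathbf 1_{E^\tau}\|_2$. Lemma 5.2(i) now gives
$$\Bigl\|\sup_J|\phi_J-\tilde\phi_J|\Bigr\|_2\lesssim L^{1/2}2^{B_0n-cm_1}\lesssim2^{-n}.$$
Since $M$ is bounded on $L^2$, we may replace $\phi$ by $\tilde\phi$ in (7.1), at a cost of $O(2^{-n})$.

For $R\in\mathcal D_{j+m_1}$ and $\xi\in\mathbb R^2$, put
$$\beta=\Bigl|\sum_{j'>j+m}U_{j'}(e_\xi\mathbf 1_R)\Bigr|.$$
This function is bounded and supported in $R^{**}$. Off $\partial_{m-m_1}R$, it vanishes outside $R\cap E$, and is $\lesssim(1+D_{j(x)}(x,\xi))^{-1}$ on $R\cap E$. Lemmas 2.3(c) and 5.1 show that $\int\beta^3\lesssim2^{-n}|R|$. By Hölder's inequality,
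$$\int\beta|g|\lesssim2^{-n/3}|R|\inf_Rg^\sharp,\qquad g^\sharp=\bigl(\mathcal M(|g|^{3/2})\bigr)^{2/3}.$$

The function $\mathbb E_{j+m_1}h_{\tau,j}$ is constant on each such $R$. So (7.1), with $\tilde\phi$ in place of $\phi$, is at most a constant times
$$2^{-n/3}\sum_{\tau,j}\int|h_{\tau,j}|\,g^\sharp\lesssim2^{-n/3}\int|g|\,Mg^\sharp\lesssim2^{-n/3}.\qquad∎$$

*Proof of Lemma 5.6.* Let $x\in E_\tau$ and $j\in\sigma'(x)$. The hypotheses give $j\ge j_\tau+m$ and $D_j(x,\xi_\tau)\le2^{-m}$. Since $m\ge2m_1$, Lemma 5.2(iii) gives
$$
R_{j-m_1}(x)^{**}\subset R_\tau. \tag{7.2}
$$

*Removing the modulation.* Put $f_\tau=e_{-\xi_\tau}f\mathbf 1_{R_\tau}$. On $E_\tau$,
$$|T_jf-e_{\xi_\tau}S_jf_\tau|\lesssim D_j(x,\xi_\tau)\,Mf.$$
The sum of these errors over $j\in\sigma'(x)$ is $\lesssim2^{-m}Mf$.

Next write $S_j=\sum_{k,l}S_j^{k,l}$, and let $s\in\{2,q\}$. The sets $E_\tau$ are disjoint. By Lemmas 3.5 and 5.2(i), the terms with $(k,l)\notin[-m_1,m_1)^2$ contribute an operator with $L^s$ norm $\lesssim2^{-cm_1}L^{1/s}\lesssim2^{-n}$.

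There remain $O(n^2)$ pairs $(k,l)$. Fix one of them, and put
$$U_\tau f=e_{\xi_\tau}\mathbf 1_{E_\tau}\sum_{j\in\sigma'(x)}S_j^{k,l}f_\tau.$$
It suffices to show that $\sum_\tau U_\tau$ has $L^q$ norm $\lesssim n^2$ and $L^2$ norm $\lesssim2^{-n/2}$.

*One tree.* Let $Y_J=\sum_{j\le J}S_j^{k,l}f_\tau$, which is constant on the cubes of generation $J+m_1$. Let $j_+(x)=\max\sigma'(x)$. Partition $\{S_*^{k,l}f_\tau>\lambda\}$ into cubes $R\in\mathcal D_{J+m_1}$, according to the first $J$ with $|Y_J|>\lambda$.

A point $x\in R\cap E_\tau$ with $j_+(x)\ge J$ belongs to the set of Lemma 5.1 for $(R,\xi_\tau)$, with witness $j_+(x)+m$. Therefore
$$|\{|U_\tau f|>2\lambda\}|\lesssim2^{-n}\,|\{S_*^{k,l}f_\tau>\lambda\}|.$$
By Lemma 3.5,
$$
\|U_\tau f\|_s\lesssim2^{-n/s}\|f\mathbf 1_{R_\tau}\|_s,\qquad s\in\{2,q\}. \tag{7.3}
$$
Summing $q$th powers gives the $L^q$ bound, because $2^{-n}L\lesssim n^2$.

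*Different trees.* By (7.2), we may write $U_\tau^*g=e_{\xi_\tau}H_\tau$, where $H_\tau=\sum_jH_{\tau,j}$ and
$$H_{\tau,j}=(S_j^{k,l})^*\bigl(e_{-\xi_\tau}g\mathbf 1_{E_{\tau,j}}\bigr),\qquad E_{\tau,j}=\{x\in E_\tau:j\in\sigma'(x)\}.$$
The function $H_{\tau,j}$ lies in the range of $\mathbb D_{j+l}$. It is supported in the union of the sets $R_{j-m_1}(x)^*$ with $x\in E_{\tau,j}$, and hence in $R_\tau$.

Let $\tau\ne\tau'$ and $\zeta=\xi_\tau-\xi_{\tau'}$. The terms of $\langle U_\tau^*g,U_{\tau'}^*g\rangle$ with $j\le j'$ add up to
$$
\sum_{j'}\int e_\zeta\cdot(\mathbb E_{j'+l+1}H_\tau)\,\overline{H_{\tau',j'}}. \tag{7.4}
$$
The product of the last two factors is constant on each $R\in\mathcal D_{j'+m_1}$. Its modulus is at most $2M_dH_\tau\cdot M_dH_{\tau'}$.

Suppose that this product is nonzero on $R$. Then there are $j\le j'$, $x\in E_{\tau,j}$ and $x'\in E_{\tau',j'}$ with
$$R\subset R_{j-m_1}(x)^*\cap R_{j'-m_1}(x')^*.$$
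By (7.2), $x'\in R_\tau$. Also $j_\tau\le j'$. But the hypothesis says that $\tau\notin\mathcal T(x',j'+m)$, so $D_{j'}(x',\xi_\tau)>2^m$. It follows that $2^{-j'}|\zeta\cdot v(x')|\ge2^m-1$. By (2.4),
$$\|\zeta\|_R\gtrsim2^{m-Cm_1}.$$

Again by (2.4), the average of $e_\zeta$ over $R$ is $O(\|\zeta\|_R^{-1})$, and $\|\zeta\|_R$ decreases geometrically along nested cubes. So the sum over $j'$ is geometric, and (7.4) is at most a constant times
$$2^{Cm_1-m}\int_{R_\tau\cap R_{\tau'}}M_dH_\tau\cdot M_dH_{\tau'}.$$
The terms with $j>j'$ are treated in the same way.

Now sum over $\tau,\tau'$. By Lemma 5.2(i), Doob's inequality and (7.3),
$$
\Bigl\|\sum_\tau U_\tau^*g\Bigr\|_2^2\lesssim\bigl(1+L\,2^{Cm_1-m}\bigr)\sum_\tau\|H_\tau\|_2^2\lesssim2^{-n}\sum_\tau\|g\mathbf 1_{E_\tau}\|_2^2\le2^{-n}\|g\|_2^2,
$$
provided that $B_2$ is large in terms of $B_1$. This proves the Forest Lemma, and completes the proof of Lemma 2.5. ∎
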